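\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\diam}{\mathrm{diam}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Conjugate points and $C^0$-Anosov geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Klingenberg, a closed Riemannian manifold with Anosov geodesic flow has no conjugate points. We show that, on aspherical manifolds of any dimension, this holds for purely topological reasons: it suffices that the geodesic flow has continuous stable and unstable foliations with local product structure, for instance because it is topologically conjugate to an Anosov flow. Nothing is assumed on the linearized flow, and the closed geodesics may be degenerate. Without asphericity, we show that the fundamental group is Gromov hyperbolic.
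\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi_t$ be the flow of a nowhere vanishing vector field on a closed manifold $N$. We call it \emph{$C^0$-Anosov} when it preserves two topological foliations $W^s$ and $W^u$, whose dimensions are positive and add up to $\dim(N)-1$, with the following properties for all sufficiently small $\epsilon>0$. Here $W^{s}_\epsilon(v)$ is the connected component of $v$ in the intersection of its leaf with the closed $\epsilon$-ball centered at $v$, and likewise for $W^u_\epsilon(v)$.
\begin{enumerate}[(i)]
\setlength{\itemsep}{3pt}
\item The diameters of $\phi_t(W^s_\epsilon(v))$ and $\phi_{-t}(W^u_\epsilon(v))$ tend to $0$ as $t\to\infty$, uniformly in $v\in N$.
\item There is $\delta>0$ such that, whenever $d(v,w)\leq\delta$, there is a unique pair $(\tau,z)$ with $|\tau|\leq\epsilon$ and $z\in W^s_\epsilon(\phi_\tau(v))\cap W^u_\epsilon(w)$.
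\end{enumerate}
These are the canonical coordinates of Bowen \cite{Bow72}, which Pollicott \cite{Pol87} took as the definition of a Smale flow, except that no rate is imposed in (i). Every flow that is conjugate to an Anosov flow by a time preserving homeomorphism is $C^0$-Anosov. Every $C^0$-Anosov flow is expansive.

We are interested in the geodesic flow on the unit tangent bundle $SM$ of a closed connected Riemannian manifold $M$ of dimension $n\geq2$. When this flow is Anosov, $M$ has no conjugate points. This is a theorem of Klingenberg \cite{Kli74}. Other proofs are due to Anosov \cite{Ano85} and Ma\~n\'e \cite{Man87}, and the original Morse theoretic argument was recently completed by Assouline and Mazzucchelli \cite{AM26}. All these proofs use the stable bundle of the linearized flow, and it is natural to ask whether the topological dynamics alone already excludes conjugate points.

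For surfaces it does: M.~Paternain \cite{Pat93} proved that expansiveness is enough. His proof relies on the structure of expansive flows in dimension three, and the question has remained open for $n\geq3$. In the opposite direction, Ruggiero \cite{Rug94,Rug97} showed that if the geodesic flow is expansive and there are no conjugate points, then the flow has a local product structure and $\pi_1(M)$ is Gromov hyperbolic. Such flows need not be Anosov, as one sees from a surface whose curvature vanishes along a closed geodesic and is negative elsewhere.

Manifolds without conjugate points are aspherical. Our main result shows that Klingenberg's theorem is topological on this class of manifolds.

\begin{MainThm}\label{mt:A}
On any closed aspherical Riemannian manifold whose geodesic flow is $C^0$-Anosov, the following assertions hold.
\begin{enumerate}[$(i)$]
\setlength{\itemsep}{3pt}
\item There are no conjugate points.
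\item Each non-trivial free homotopy class contains exactly one closed geodesic, and the trivial class contains none.
\end{enumerate}
In particular, this applies when the geodesic flow is topologically conjugate to an Anosov flow.
\end{MainThm}

Along the way we obtain Ruggiero's conclusion on the fundamental group, assuming neither asphericity nor the absence of conjugate points.

\begin{MainThm}\label{mt:B}
Any closed Riemannian manifold whose geodesic flow is $C^0$-Anosov has Gromov hyperbolic fundamental group.
\end{MainThm}

We do not settle the extension of Paternain's theorem in full. Non-aspherical manifolds are not excluded here, and the foliations are used in an essential way, so that general expansive flows are not covered.

The scheme of \cite{Kli74,AM26} consists in showing that all closed geodesics have even index, so that no cancellation occurs in the Morse theory of the energy. In our setting, the orientations of the foliations only tell us that the local homology $V_*(\gamma)$ of every closed geodesic has Euler characteristic $1$. For a degenerate $\gamma$ this does not prevent $V_*(\gamma)$ from having classes of odd degree, and our main task is to rule them out.

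The argument goes as follows. If $V_*(\gamma)$ is non-trivial in a low degree, then $\gamma$ almost minimizes the length in a tube, away from a bounded number of places that we call defects. We show that its local homology is then carried by loops that coincide with $\gamma$ away from the defects. When $\gamma$ is long, such loops can be concatenated, and a class of degree $q$ for $\gamma$ produces a class of degree $kq$ for the iterate $\gamma^k$. Since the degrees of $V_*(\gamma^k)$ differ by at most $2n-2$ for every $k$, the local homology of $\gamma$ is concentrated in one degree, which must be even. Thus, in each odd degree, only finitely many closed geodesics have local homology. Both theorems are derived from this fact.

The homotopies that modify a long curve one piece at a time are in the spirit of Bangert and Klingenberg \cite{BK83}. The constrained minimization in Lemma~\ref{l:good} follows an idea of Mather \cite{Mat91}, and Lemma~\ref{l:window} is an elementary counterpart of the crossing energy estimate of Ginzburg and G\"urel \cite{GG14}.

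\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the properties of $C^0$-Anosov flows and of local homology that we need. In Section~\ref{s:defects} we introduce defects, and prove the concentration of the local homology. Section~\ref{s:proofs} contains the proofs of Theorems~\ref{mt:A} and~\ref{mt:B}.

\section{Preliminaries}\label{s:prelim}

Throughout the paper, the geodesic flow $\phi_t$ of $M$ is $C^0$-Anosov. We denote by $\Mt$ the universal cover, and by $\Gamma=\pi_1(M)$ its group of deck transformations. Geodesics have unit speed unless stated otherwise, and homology has rational coefficients.

\subsection{$C^0$-Anosov flows}
Orbits that stay close up to a reparametrization are synchronized.

\begin{lemma}\label{l:sync}
For every small $\epsilon>0$ there are $\delta>0$ and a function $\omega_0(R)$, tending to $0$ as $R\to\infty$, with the following property. If $h:[a,b]\to\R$ is continuous and $d(\phi_t(v),\phi_{h(t)}(w))\leq\delta$ for all $t\in[a,b]$, there is $s\in\R$ such that $|h(t)-t-s|\leq\epsilon$ for all $t\in[a,b]$, and
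\[
d(\phi_t(v),\phi_{t+s}(w))\leq\omega_0(R),\qquad\forall t\in[a+R,b-R].
\]
\end{lemma}

\begin{proof}
Property (ii) provides $|\tau_t|\leq\epsilon$ and $z_t\in W^s_\epsilon(\phi_{t+\tau_t}(v))\cap W^u_\epsilon(\phi_{h(t)}(w))$. By the invariance of the foliations and by the uniqueness in (ii), applied with $2\epsilon$, the quantities $z:=\phi_{-h(t)}(z_t)$ and $s:=h(t)-t-\tau_t$ are locally constant in $t$, hence constant. Let $t\in[a+R,b-R]$. Property (i), applied to $z_a$ and to $z_b$, shows that the distances from $\phi_{t+s}(z)$ to $\phi_t(v)$ and to $\phi_{t+s}(w)$ are uniformly small for large $R$.
\end{proof}

In particular the flow is expansive. A \emph{$\delta$-pseudo-orbit} is a sequence of orbit segments of duration at least $1$, each one ending within distance $\delta$ of the beginning of the next. An expansive flow with canonical coordinates has the shadowing property \cite{Bow72,Tho91}: for every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit stays $\epsilon$-close to a reparametrized orbit. By expansiveness, a periodic pseudo-orbit is shadowed by a closed orbit.

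Since the geodesic flow preserves a volume and $SM$ is connected, any two points of $SM$ are joined by a $\delta$-pseudo-orbit, for every $\delta>0$.

\subsection{Broken geodesics}\label{ss:broken}
We fix $r>0$ much smaller than the injectivity radius, and then $\epsilon>0$ much smaller than $r$. Let $\gamma:\R\to\Mt$ be a geodesic, and $(t_i)_{i\in\Z}$ a sequence with $t_{i+1}-t_i\in[r,2r]$. We call the integers $i$ \emph{sites}, and from now on intervals are intervals of sites.

A \emph{configuration} is a sequence $x=(x_i)$ of vectors $x_i\in\dot\gamma(t_i)^\perp$ with $\|x\|_\infty:=\sup|x_i|\leq\epsilon$. It represents the broken geodesic with vertices $\exp(x_i)$. We set
\[
F_{[a,b]}(x):=\sum_{i=a}^{b-1}\Big(d\big(\exp(x_i),\exp(x_{i+1})\big)-(t_{i+1}-t_i)\Big),
\]
and write $\partial_iF$ for the gradient with respect to an interior variable $x_i$. We have $\partial_iF(x)=0$ if and only if the broken geodesic is smooth at its $i$-th vertex.

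Each summand vanishes at the origin together with its differential. For $\epsilon$ small, it is therefore $1$-Lipschitz in each of its two variables. There is $K\geq1$ such that the Hessian of $F_{[a,b]}$ has norm at most $K$ with respect to the $\ell^2$ norm, and $|\partial_iF(x)|\leq K\|x\|_\infty$. Unless stated otherwise, constants are independent of $\gamma$, of the subdivision, and of the interval.

Suppose that $\|x\|_\infty\leq\rho\leq\epsilon/2$, and that $F_{[a,b]}(x')\geq F_{[a,b]}(x)-e$ for every $x'$ with $\|x'\|_\infty\leq2\rho$ and the same values as $x$ at $a$ and $b$. Choosing $x_i'=x_i-K^{-1}\partial_iF(x)$ at the interior sites, we obtain
\begin{equation}\label{e:gradient}
\sum_{a<i<b}|\partial_iF(x)|^2\leq2Ke.
\end{equation}

\begin{lemma}\label{l:rigid}
If $\epsilon$ is small enough, the following assertions hold.
\begin{enumerate}[$(i)$]
\setlength{\itemsep}{3pt}
\item There is a function $\omega(R)$, tending to $0$ as $R\to\infty$, such that if $\partial_lF(x)=0$ for all $a<l<b$, then
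\[
|x_i|\leq\omega(R),\qquad|F_{[i,j]}(x)|\leq\omega(R),\qquad\text{for all }a+R\leq i\leq j\leq b-R.
\]
\item For every $\eta>0$ there are $R(\eta)$ and $\kappa(\eta)>0$ such that, if $|\partial_iF(x)|\leq\kappa(\eta)$ whenever $|i-j|\leq R(\eta)$, then $|x_j|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the configuration represents a geodesic $\zeta$, with $\zeta(u_i)=\exp(x_i)$. For $\epsilon$ small, Lemma~\ref{l:sync} applies to $\dot\gamma$, $\dot\zeta$, and the piecewise linear function with $h(t_i)=u_i$. It gives $s$ such that $|u_i-t_i-s|\leq r$, and such that $\dot\zeta(t_i+s)$ is close to $\dot\gamma(t_i)$ when $i$ is far from $a$ and $b$. A geodesic that close to $\gamma$ crosses the normal disk at $\gamma(t_i)$ transversely, and only once within time $r$. Hence $|x_i|$ and $|u_i-t_i-s|$ tend to $0$ uniformly as the distance from $i$ to $\{a,b\}$ grows. It remains to note that $F_{[i,j]}(x)=(u_j-t_j)-(u_i-t_i)$.

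For (ii), fix $R(\eta)$ with $\omega(R(\eta))<\eta$. If no $\kappa(\eta)$ existed, the compactness of $SM$ would provide a limit configuration violating (i).
\end{proof}

\subsection{Local homology}\label{ss:local}
A closed geodesic of length $\ell$ in $M$, not necessarily prime, lifts to a geodesic with $\gamma(t+\ell)=\alpha\gamma(t)$ for some $\alpha\in\Gamma$. We choose the subdivision so that $t_{i+m}=t_i+\ell$, and use the same subdivision for the iterates $\gamma^k$.

Let $T_\eta$ be the space of configurations with $\|x\|_\infty\leq\eta$ that are periodic, meaning that $x_{i+m}=d\alpha(x_i)$. By Lemma~\ref{l:rigid}, the origin is the only critical point of $F:=F_{[0,m]}$ in $T_\epsilon$. In particular closed geodesics are isolated, and there are only finitely many below any given length. The \emph{local homology} of $\gamma$ is
\[
V_*(\gamma):=H_*\big(\{F\leq0\},\{F\leq0\}\setminus\{0\}\big).
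\]

The usual corner cutting homotopies identify $V_*(\gamma)$ with the local homology of the energy on a slice transverse to the time translations. We shall use the following standard facts, see \cite{GM69,Cha93,BL10}.
\begin{enumerate}[(V1)]
\setlength{\itemsep}{3pt}
\item $V_*(\gamma)$ is finite dimensional, and vanishes in degrees outside the range $[\ind(\gamma),\ind(\gamma)+2n-2]$. We have $V_0(\gamma)\neq0$ if and only if $\gamma$ is a local minimizer, and in that case $V_*(\gamma)$ has dimension $1$.
\item Two connected components of an energy sublevel set of the free loop space can merge only at the level of a closed geodesic with $V_1\neq0$.
\item Let $\alpha\in\Gamma$ have infinite order, and let $\Lambda_\alpha$ be the space of $W^{1,2}_{\mathrm{loc}}$ curves $\zeta:\R\to\Mt$ with $\zeta(t+1)=\alpha\zeta(t)$. The relative homology of the energy sublevel sets of $\Lambda_\alpha$ across a critical value is the direct sum of the groups $V_*(\gamma)$. The sum ranges over the geodesics in $\Lambda_\alpha$ at that level, up to time translation.
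\item The cross product identifies $V_*(\gamma)^{\otimes k}$ with the local homology at the origin of the function $F^{\oplus k}(x^1,\dots,x^k):=F(x^1)+\dots+F(x^k)$.
\end{enumerate}

The local homology can be read in a window of values whose size does not depend on the closed geodesic. For $a<b$, we consider the pair
\[
P_\eta(a,b):=\big(T_\eta\cap\{F\leq b\},\,T_\eta\cap\{F\leq a\}\big).
\]

\begin{lemma}\label{l:window}
For every $\eta\in(0,\epsilon/2]$ there is $\theta(\eta)>0$ such that the following assertions hold whenever $-\theta(\eta)\leq a<0\leq b\leq\theta(\eta)$.
\begin{enumerate}[$(i)$]
\setlength{\itemsep}{3pt}
\item Every class of $V_*(\gamma)$ is represented by a relative cycle in $P_\eta(a,0)$ on which $\|\nabla F\|_2\leq1$.
\item A relative cycle in $P_\eta(a,0)$ that is non-zero in $V_*(\gamma)$ is non-zero in $H_*(P_\eta(a,b))$.
\item If $V_q(\gamma)=0$, the homomorphism $H_q(P_{\eta/2}(a,b))\to H_q(P_\eta(a,b))$ vanishes.
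\end{enumerate}
The same holds for $F^{\oplus k}$ on $T_\eta^k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:rigid}(ii), we have $\|\nabla F\|_2\geq\kappa:=\kappa(\eta/4)$ outside $T_{\eta/4}$. Choose $\theta(\eta)\leq\min\{\kappa\eta/4,1/(4K)\}$, and let $s\in[\eta/4,\eta]$. An anti-gradient trajectory starting in $T_s$ stays in $T_{s+\eta/4}$ as long as $F$ has dropped by at most $\theta(\eta)$. Since the origin is the only critical point, the deformation lemmas \cite{Cha93} provide two homotopies within $T_{s+\eta/4}$. The first pushes $T_s\cap\{F\leq b\}$ into $\{F\leq0\}$. The second pushes $T_s\cap\{F\leq0\}\setminus\{0\}$ into $\{F\leq a\}$. Each one fixes the points that are already in its target.

The first homotopy gives (ii). For (iii), we use it to move a class into $P_{3\eta/4}(a,0)$. By exactness, the class then has a representative that avoids the origin, and the second homotopy shows that it vanishes.

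For (i), take a representative supported very close to the origin, and attach to it the trace of its boundary under the second homotopy. Along the anti-gradient flow we have
\[
\tfrac{d}{dt}\|\nabla F\|_2^2\leq2K\|\nabla F\|_2^2=-2K\tfrac d{dt}F,
\]
which gives the bound on the gradient.
\end{proof}

\section{Closed geodesics with few defects}\label{s:defects}

\subsection{Good intervals}
The notions of this section depend on a radius $\varrho\in(0,\epsilon/16]$, and on two constants $L$ and $g>0$ that will be determined by $\varrho$. An interval $I=[a,a+L]$ is \emph{bad} when there is a configuration $y$, supported in the interior of $I$, with $\|y\|_\infty\leq2\varrho$ and $F_I(y)\leq-g$. An interval is \emph{good} when it contains no bad interval. This local condition has a global consequence.

\begin{lemma}\label{l:good}
Given $\varrho$, one can choose $L$ and $g$ so that the following holds. For every $\beta>0$ there is $R$ such that, if $[a-R,b+R]$ is good, then
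\[
F_{[a,b]}(x)\geq-\beta-|x_a|-|x_b|\qquad\text{whenever }\|x\|_\infty\leq\varrho.
\]
\end{lemma}

\begin{proof}
We take $R>L$, and let $y$ minimize $F_{[a-R,b+R]}$ under the constraint $\|y\|_\infty\leq\varrho$. Consider a subinterval $[i,j]$ of length at most $L$. Replacing the interior coordinates by $0$, we see that $F_{[i,j]}(y)\leq|y_i|+|y_j|$. By goodness, any $y'$ with the same values at $i$ and $j$ and with $\|y'\|_\infty\leq2\varrho$ satisfies $F_{[i,j]}(y')\geq-g-|y_i|-|y_j|$. Therefore \eqref{e:gradient} gives
\begin{equation}\label{e:local}
\sum_{i<l<j}|\partial_lF(y)|^2\leq2K\big(g+2|y_i|+2|y_j|\big).
\end{equation}

Choose $g$ with $10Kg\leq\kappa(\varrho)^2$. By \eqref{e:local}, at most $2K(g+4\varrho)/\kappa(g)^2$ interior sites of $[i,j]$ satisfy $|\partial_lF(y)|>\kappa(g)$. Lemma~\ref{l:rigid}(ii) then provides $L_0$, independent of $L$, such that if $L\geq L_0$ every subinterval of length $L_0$ contains a site where $|y_l|<g$. We set $L:=2(L_0+R(\varrho)+1)$.

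Let $l$ be a site at distance at least $L$ from the ends of $[a-R,b+R]$. We can find $i<l-R(\varrho)$ and $j>l+R(\varrho)$ with $j-i\leq L$ and $|y_i|,|y_j|<g$. By \eqref{e:local} and Lemma~\ref{l:rigid}(ii), we have $|y_l|<\varrho$. The constraint is thus inactive at $l$, and $\partial_lF(y)=0$.

By Lemma~\ref{l:rigid}(i), the numbers $|y_a|$, $|y_b|$ and $|F_{[a,b]}(y)|$ are at most $\omega(R-L)$. Finally, the minimality of $y$ implies
\[
F_{[a,b]}(x)\geq F_{[a,b]}(y)-|x_a-y_a|-|x_b-y_b|\geq-3\omega(R-L)-|x_a|-|x_b|.\qedhere
\]
\end{proof}

From now on, $L$ and $g$ are the constants of Lemma~\ref{l:good}. We say that a closed geodesic \emph{has at most $D$ defects} when there is a non-empty $m$-periodic set of sites, with at most $D$ elements per period, such that every interval avoiding it is good. The elements of this set are the defects. The iterate $\gamma^k$ then has at most $kD$ defects.

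\begin{corollary}\label{c:lower}
For all $\varrho$, $D$ and $\beta>0$ there is $\eta\in(0,\beta]$ with the following property. If $\gamma$ has at most $D$ defects, $x\in T_\eta$ and $F(x)\leq\beta/2$, then $F_I(x)\leq\beta$ for every interval $I$ of length at most $m$.
\end{corollary}

\begin{proof}
Let $R$ be given by Lemma~\ref{l:good} for the constant $\beta/(4D+4)$. The complement $I'$ of $I$ in a period splits into at most $D+1$ intervals at distance more than $R$ from the defects, and at most $D(2R+2)$ intervals of length one. Hence
\[
F_{I'}(x)\geq-\beta/4-2(D+1)\eta-2D(2R+2)\eta.
\]
For $\eta$ small this is at least $-\beta/2$, and $F_I=F-F_{I'}$.
\end{proof}

\subsection{Flattening}
In the interior of a good interval, a family of configurations can be pushed onto the geodesic at an arbitrarily small cost. It will be important that this cost is chosen after the size of the family.

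\begin{lemma}\label{l:flatten}
For every $\eta\in(0,\varrho/2]$ there is $\beta>0$ such that, for every $\theta>0$, there is $R$ with the following property. Let $I=[a-R,b+R]$ be good. Let $\mathcal K$ be the space of configurations $x$ on $I$ such that $\|x\|_\infty\leq\beta$ and $F_{I'}(x)\leq\beta$ for all subintervals $I'\subset I$. Then there is a continuous deformation $h_s$ of $\mathcal K$, with $s\in[0,1]$ and $h_0$ the inclusion, such that:
\begin{enumerate}[$(i)$]
\setlength{\itemsep}{3pt}
\item $h_s(0)=0$, and $h_s$ does not change the coordinates at the two ends of $I$;
\item $\|h_s(x)\|_\infty\leq\eta$ and $F_I(h_s(x))\leq F_I(x)+\theta$;
\item $h_1(x)$ vanishes on $[a,b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose the constants. Take $\beta<\eta/2$ with $8K\beta\leq\kappa(\eta/2)^2$. Given $\theta$, take $\mu\leq\min\{\beta,\theta/10\}$ with $8K\mu\leq\kappa(\theta/10)^2$.

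By Lemma~\ref{l:rigid}(i), a configuration of norm at most $\nu$ that is critical at the interior sites of an interval $I'$ satisfies $|F_{I'}|\leq\omega(R')+4R'\nu$ for every $R'$. We fix $\nu\leq\mu/2$ so small that this forces $|F_{I'}|\leq\mu/4$. We set $\kappa:=\kappa(\nu)$ and $\tau:=\mu/8$, and fix an integer $Q>4\beta/(\tau\kappa^2)$.

Consider nested intervals
\[
I\supset I_{-1}\supset I_0\supset\dots\supset I_Q\supset[a,b],
\]
each obtained from the previous one by removing $S$ sites at both ends. This defines $R$. We take $S$ larger than $R(\eta/2)+1$, $R(\nu)+1$ and $R(\theta/10)+1$. By Lemma~\ref{l:good}, we can also require that
\begin{equation}\label{e:almost_min}
F_{[i,j]}(x)\geq-\mu-|x_i|-|x_j|\qquad\text{for }[i,j]\subset I_{-1},\ \|x\|_\infty\leq\varrho.
\end{equation}
Finally, let $\lambda\geq1$ be so large that, for each $l$, every configuration on $I_l$ with $\|x\|_\infty\leq\nu$ and $|\partial_iF(x)|\leq\kappa\lambda^{-1/2}$ at the interior sites satisfies $F_{I_l}(x)\leq\mu/2$. Such a $\lambda$ exists by compactness and by the choice of $\nu$. It may depend on $\gamma$ and $I$.

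For $l=0,\dots,Q-1$ in turn, we apply for time $\tau$ the flow
\[
\dot x_i=-\lambda_i\,\partial_iF(x),\qquad i\text{ an interior site of }I_l,
\]
where $\lambda_i=1$ at the two ends of $I_{l+1}$ and $\lambda_i=\lambda$ elsewhere. The remaining coordinates are frozen.

Throughout these $Q$ stages $F_{I_{-1}}$ does not increase. As long as $\|x\|_\infty\leq\eta$, its value lies in $[-3\beta,\beta]$ by \eqref{e:almost_min}, and \eqref{e:gradient} gives $|\partial_iF|\leq\kappa(\eta/2)$ in the interior of $I_{-1}$. By Lemma~\ref{l:rigid}(ii), this forces $|x_i|<\eta/2$ on $I_0$. Hence the flows are well defined, and $\|x\|_\infty$ never reaches $\eta$.

Follow one configuration. Since $F_{I_{-1}}$ drops by at most $4\beta$ in total, there is a stage $l$ in which it drops by less than $\tau\kappa^2$. At some moment of that stage,
\[
\sum_i\lambda_i|\partial_iF(x)|^2<\kappa^2.
\]
At that moment $|x_i|<\nu$ on $I_{l+1}$ by Lemma~\ref{l:rigid}(ii), and $F_{I_{l+1}}\leq\mu/2$ by the choice of $\lambda$.

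The motion of the interior sites of $I_{l+1}$ can only decrease $F_{I_{l+1}}$. Its two ends move with speed at most $2$ until the stage is over, and are frozen afterwards. Therefore, after the last stage, we have $F_{I_{l+1}}\leq\mu$ and $|x_i|\leq\mu$ at the ends of $I_{l+1}$. By \eqref{e:almost_min}, \eqref{e:gradient} and Lemma~\ref{l:rigid}(ii), we conclude that
\[
|x_i|<\theta/10,\qquad\forall i\in[a-1,b+1].
\]
The stage $l$ depends on the configuration, but this conclusion does not.

To complete the deformation, we shrink $x_a,x_{a+1},\dots,x_b$ linearly to $0$, one after the other. While $x_j$ is being shrunk, $F_{[a-1,j+1]}$ is at most $4\theta/10$. Before the shrinking of $x_a$ began, it was at least $-3\theta/10$ by \eqref{e:almost_min}. Thus $F_I$ increases by less than $\theta$.
\end{proof}

\subsection{Concentration of the local homology}

\begin{proposition}\label{p:concentration}
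For all $\varrho$ and $D$ there are $J$ and $\ell_0$ such that every closed geodesic $\gamma$ with at most $D$ defects has the following properties.
\begin{enumerate}[$(i)$]
\setlength{\itemsep}{3pt}
\item $V_q(\gamma)=0$ for all $q>J$.
\item If the length of $\gamma$ is at least $\ell_0$, then $V_q(\gamma)\neq0$ for at most one degree $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k:=2n-1$. We choose radii $\eta_1<\eta_2<\eta_3<\eta_4$, starting from the largest one $\eta_4:=\varrho/2$. Let $\beta'$ be given by Lemma~\ref{l:flatten} for $\eta_4$, and $\eta_3$ by Corollary~\ref{c:lower} for $kD$ and $\beta'$. Set $\eta_2:=\eta_3/2$. Let $\beta$ be given by Lemma~\ref{l:flatten} for $\eta_2/2$, and $\eta_1$ by Corollary~\ref{c:lower} for $D$ and $\beta$. Then fix $\theta>0$ with
\[
4\theta\leq\min\{\beta,\beta',\theta(\eta_1),\dots,\theta(\eta_4)\}.
\]
Let $R$ be given by Lemma~\ref{l:flatten} for the radius $\eta_2/2$ and the cost $\theta/(kD)$, and $R'$ for the radius $\eta_4$ and the cost $\theta/k$.

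Suppose that $V_q(\gamma)\neq0$. By Lemma~\ref{l:window}(i), a non-zero class is represented by a relative cycle $z$ in $P_{\eta_1}(-4\theta,0)$. By Corollary~\ref{c:lower}, we can apply Lemma~\ref{l:flatten} simultaneously on all the maximal intervals without defects that have length at least $2R$. This deforms $z$, within the pair
\[
P_{\eta_2/2}(-4\theta+\theta/k,\ \theta/k),
\]
to a relative cycle $z'$ whose configurations vanish at all sites at distance more than $R$ from the defects.

These configurations lie in a linear subspace of dimension at most $J:=D(2R+1)(n-1)$. By Lemma~\ref{l:window}(ii), $z'$ is non-zero in $H_q(P_{\eta_2}(-2\theta,2\theta))$. It is also a relative cycle in the pair of open subsets of that subspace defined by $\|x\|_\infty<\eta_2$ and by $F<2\theta$, respectively $F<-2\theta$. Therefore $q\leq J$, which proves (i).

If $\gamma$ is long enough, there is a site $c$ such that $[c-R',c+R']$ lies at distance more than $R$ from the defects. We claim that, in this case,
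\begin{equation}\label{e:power}
V_{kq}(\gamma^k)\neq0.
\end{equation}
We denote by $P^{(k)}$ and $P^{\oplus k}$ the pairs associated with $\gamma^k$ and with $F^{\oplus k}$. Concatenation at $c$ identifies the $k$-tuples of configurations of $\gamma$ that vanish at $c$ with the configurations of $\gamma^k$ that vanish on $c+m\Z$. Under this identification, $F^{\oplus k}$ becomes the function $F$ of $\gamma^k$. The cross product $z'\times\dots\times z'$ thus defines a relative cycle $w$ of degree $kq$ in $P^{(k)}_{\eta_2}(-3\theta,\theta)$.

In the other direction, we apply Corollary~\ref{c:lower} and Lemma~\ref{l:flatten} to $\gamma^k$, on the $k$ copies of $[c-R',c+R']$, and then cut at the sites of $c+m\Z$. This gives a map of pairs
\[
\Phi:P^{(k)}_{\eta_3}(-3\theta,\theta)\to P^{\oplus k}_{\eta_4}(-2\theta,2\theta).
\]
The configurations of $w$ vanish on the copies of $[c-R',c+R']$, so the deformation does not move them. Hence $\Phi(w)=z'\times\dots\times z'$. In the target of $\Phi$, this cycle is homologous to $z\times\dots\times z$, which is non-zero by (V4) and Lemma~\ref{l:window}(ii). Therefore $w$ is non-zero in $H_{kq}(P^{(k)}_{\eta_3}(-3\theta,\theta))$, and \eqref{e:power} follows from Lemma~\ref{l:window}(iii).

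If $V_q(\gamma)$ and $V_{q'}(\gamma)$ are both non-zero, then \eqref{e:power} and (V1) give $k|q-q'|\leq2n-2<k$. Hence $q=q'$.
\end{proof}

\subsection{Local homology in low degree}
Many bad intervals provide many independent ways of shortening a closed geodesic, and this kills its local homology in low degrees.

\begin{proposition}\label{p:few}
For every $J$ there are $\varrho$ and $D$ such that every closed geodesic $\gamma$ with $V_q(\gamma)\neq0$ for some $q\leq J$ has at most $D$ defects.
\end{proposition}

\begin{proof}
Set $\theta:=\min\{\theta(\epsilon/4),\theta(\epsilon/2)\}$, and choose $\varrho\leq\epsilon/16$ with $9(J+1)\varrho\leq\theta/2$. This determines $L$ and $g$. Choose an integer $p$ with $pg\geq\theta$, and $\rho>0$ with $4pL\rho\leq\varrho$.

It is enough to bound the number of pairwise disjoint bad intervals in $\Z/m\Z$. Indeed, the sites of a maximal family of such intervals, together with one arbitrary site, can be taken as defects. If $m\leq L$ we simply take all sites.

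Assume that there are $p$ disjoint bad intervals in each of more than $(2R(\rho)+1)/\kappa(\rho)^2$ mutually disjoint groups. For each of these intervals, let $y$ minimize $F$ among the configurations supported in its interior with $\|y\|_\infty\leq2\varrho$, so that $F(y)\leq-g$. Let $y^{<j}$ and $y^{>j}$ be the parts of $y$ on the two sides of a site $j$. Then
\[
F(y^{<j})+F(y^{>j})\leq F(y)+4\varrho,\qquad F(y^{>j})\geq F(y),
\]
and so $F(y^{<j})\leq4\varrho$. Switching on the coordinates of $y$ linearly from left to right, we therefore obtain a path from $0$ to $y$ along which $F\leq8\varrho$. We do so for the intervals of a group $G$ one after the other. The result is a path $y_G(s)$, $s\in[0,1]$, with
\[
y_G(0)=0,\qquad F(y_G(s))\leq8\varrho,\qquad F(y_G(1))\leq-\theta.
\]

Call $G$ \emph{quiet} for a configuration $x$ when $|x_i|<\rho$ on all the intervals of $G$. In that case
\[
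|F(x+y_G(s))-F(x)-F(y_G(s))|\leq4pL\rho\leq\varrho.
\]
The changes of $F$ produced by different groups add up, since they affect different summands. If $\|\nabla F(x)\|_2\leq1$, at most $1/\kappa(\rho)^2$ sites satisfy $|\partial_iF(x)|>\kappa(\rho)$. By Lemma~\ref{l:rigid}(ii), some group is then quiet for $x$.

By Lemma~\ref{l:window}(i), a non-zero class of $V_q(\gamma)$ is represented by a relative cycle in $P_{\epsilon/4}(-\theta,0)$ on which $\|\nabla F\|_2\leq1$. We regard it as the image of a chain under a map $z$ from a finite $q$-dimensional simplicial complex. After subdividing the complex, we can assign to each vertex a group that is quiet on the image of its star.

Let $b_G$ be the sum of the barycentric coordinates of the vertices assigned to $G$, and set $\chi_G:=\min\{1,(q+1)b_G\}$. At each point, at most $q+1$ of the functions $\chi_G$ are non-zero, and at least one is equal to $1$. Along the homotopy
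\[
z+\sum_Gy_G(s\chi_G),\qquad s\in[0,1],
\]
the value of $F$ increases by at most $9(q+1)\varrho\leq\theta/2$. At $s=1$ it is at most $-\theta/2$ everywhere. Thus our cycle vanishes in $H_q(P_{\epsilon/2}(-\theta/2,\theta/2))$, which contradicts Lemma~\ref{l:window}(ii).
\end{proof}

\section{Closed geodesics of $C^0$-Anosov geodesic flows}\label{s:proofs}

For $n=2$, Theorem~\ref{mt:A}(i) is contained in \cite{Pat93}, and Theorem~\ref{mt:B} then follows from \cite{Rug94}. Finite groups are Gromov hyperbolic, and closed aspherical manifolds have infinite fundamental group. Except in the proof of Theorem~\ref{mt:A}(ii), we therefore assume that $n\geq3$ and that $\Gamma$ is infinite.

\subsection{Parity of the local homology}
The next statement replaces the parity of the indices in \cite{Kli74} and \cite[Prop.~4.1]{AM26}. As in those papers, the sign is determined by comparison with a shortest closed geodesic.

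\begin{proposition}\label{p:euler}
Every closed geodesic $\gamma$ satisfies
\[
\chi(\gamma):=\sum_q(-1)^q\dim V_q(\gamma)=1.
\]
\end{proposition}

\begin{proof}
The number $\chi(\gamma)$ is the degree of $\nabla F$ at the origin. Let $P$ be the Poincar\'e map of $\gamma$, and $i(P)$ the index of its fixed point $v=\dot\gamma(0)$. Let $o(\gamma)=\pm1$ according to whether $\gamma$ preserves or reverses the orientation of $M$. Hill's formula \cite{BT10} states that the determinant of the Hessian of $F$ is a positive multiple of $(-1)^{n-1}o(\gamma)\det(I-dP)$. It holds for general discrete Lagrangians, and in particular after adding a small generic linear function to $F$. Summing over the resulting non-degenerate critical points, we obtain
\[
\chi(\gamma)=(-1)^{n-1}o(\gamma)\,i(P).
\]

For $x\in W^u(v)$ and $y\in W^s(v)$ close to $v$, property (ii) of the definition provides a point of $W^s_\epsilon(\phi_\tau(x))\cap W^u_\epsilon(y)$. We project it along the flow to a cross section at $v$. By the uniqueness in (ii), this defines a continuous injective map of $(x,y)$, which is a local homeomorphism by invariance of domain. It conjugates $P$ to $B\times A$, where $B$ and $A$ are the restrictions of $\phi_\ell$ to $W^u(v)$ and $W^s(v)$, and $\ell$ is the length of $\gamma$.

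The point $v$ is uniformly attracting for $A$ and $B^{-1}$, so $i(A)=i(B^{-1})=1$. In a chart centered at $v$ we have $\mathrm{id}-B=-(\mathrm{id}-B^{-1})\circ B$. Therefore
\[
i(P)=i(B)=(-1)^{\dim W^u}\deg(B).
\]
The sign $\deg(B)$ is the monodromy of the orientations of $W^u$ along the closed orbit. Since $n\geq3$, we have $\pi_1(SM)\cong\Gamma$. We conclude that $\chi(\gamma)=e\,w(\alpha)$, where $\alpha\in\Gamma$ represents the free homotopy class of $\gamma$, $w:\Gamma\to\{\pm1\}$ is a homomorphism, and $e=\pm1$ is a constant.

Every non-trivial class contains a shortest closed geodesic, which has $\chi=1$ by (V1). Hence $w(\alpha)=e$ for all $\alpha\neq1$. Since $\Gamma$ is infinite, the kernel of $w$ is non-trivial. Thus $e=1$ and $w\equiv1$.
\end{proof}

\begin{corollary}\label{c:odd}
For each odd $q$, the closed geodesics $\gamma$ with $V_q(\gamma)\neq0$ have bounded length.
\end{corollary}

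\begin{proof}
Otherwise, by Propositions~\ref{p:few} and~\ref{p:concentration}(ii), some closed geodesic would have non-trivial local homology concentrated in degree $q$. It would have $\chi<0$, contradicting Proposition~\ref{p:euler}.
\end{proof}

\subsection{The fundamental group}
A \emph{line} is a geodesic $\R\to\Mt$ that minimizes the distance between any two of its points. Since $\Gamma$ is infinite, the vectors tangent to lines project onto a non-empty compact invariant set $\mathcal M\subset SM$.

For the rest of the paper we fix $\varrho:=\epsilon/16$. Let $\mathcal U$ be a neighborhood of $\mathcal M$ such that the lift of any geodesic segment of length at most $2rL$ starting in $\mathcal U$ is longer than the distance between its ends by less than $g$. If $\dot\gamma(t_a)$ projects into $\mathcal U$, then the interval $[a,a+L]$ is not bad.

\begin{lemma}\label{l:no_contractible}
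No contractible closed geodesic has all its tangent vectors in $\mathcal U$.
\end{lemma}

\begin{proof}
Let $\gamma$ be such a closed geodesic. All its intervals are good. By Lemma~\ref{l:good}, we have $F_I(x)\geq-2\varrho$ for every interval $I$ and every configuration with $\|x\|_\infty\leq\varrho$. Applying this to many periods of a periodic configuration, we find that $F\geq0$ on $T_\varrho$, for $\gamma$ and for all its iterates.

Each iterate is therefore an isolated local minimizer, and creates a new connected component of the energy sublevel sets. This component eventually merges with the one containing the constant loops. By (V2), there are arbitrarily long closed geodesics with $V_1\neq0$. This contradicts Corollary~\ref{c:odd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:B}]
We claim that there is $j\geq1$ such that every closed curve in $\Mt$ of length at least $j$ has a subarc of length at most $j$ that can be shortened by $1/j$ with fixed ends.

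If not, take a counterexample $c_j$ for each $j$, parametrized by arclength. Any sequence of time translates of the $c_j$ has a subsequence converging, up to deck transformations, to a line. Divide $c_j$ into arcs of length between $1$ and $2$. For large $j$, each of these arcs is uniformly close, together with the adjacent ones, to a segment of a line. In this way we obtain periodic pseudo-orbits in $\mathcal M$ that follow the $c_j$, and whose jumps tend to $0$. For large $j$ they are shadowed by contractible closed geodesics lying in $\mathcal U$. This contradicts Lemma~\ref{l:no_contractible}, and proves the claim.

Applying the claim repeatedly, we decompose any closed curve of length $\ell$ in $\Mt$ into at most $j\ell+1$ closed curves of length at most $2j$. This is a linear isoperimetric inequality. Hence $\Mt$ and $\Gamma$ are Gromov hyperbolic \cite[Th.~III.H.2.9]{BH99}.
\end{proof}

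\subsection{Proof of Theorem~\ref{mt:A}}
We now assume that $M$ is aspherical, and treat the two assertions in turn.

\begin{proof}[Proof of Theorem~\ref{mt:A}(i)]
Assume by contradiction that some geodesic segment contains a pair of conjugate points in its interior. All nearby segments then have the same property.

Choose a line $\sigma$ whose tangent vector $v=\dot\sigma(0)$ projects to a recurrent point of $\mathcal M$. There are $T_j\to\infty$ and $\beta_j\in\Gamma$ with $\beta_j^{-1}\dot\sigma(T_j)\to v$. By Theorem~\ref{mt:B}, the line $\sigma$ has distinct endpoints $\xi^-$ and $\xi^+$ in the Gromov boundary of $\Mt$.

Fix a small $\delta>0$. In $SM$ there is a finite $\delta$-pseudo-orbit from the projection of $v$ to itself that includes our segment. Its lift starting at $v$ ends at $\psi v$, for some $\psi\in\Gamma$. We may assume that
\begin{equation}\label{e:no_hairpin}
\psi\xi^+\neq\xi^-.
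\end{equation}
Indeed, the identities $\psi\xi^+=\xi^-$ and $\psi^2\xi^+=\xi^-$ together would imply $\xi^+=\xi^-$. If \eqref{e:no_hairpin} fails, it is thus enough to run through the pseudo-orbit twice.

For large $j$, following the pseudo-orbit and then $\psi\sigma|_{[0,T_j]}$ gives a periodic $2\delta$-pseudo-orbit in $SM$. It is shadowed by a closed geodesic $\gamma_j$ in the free homotopy class of $\alpha_j:=\psi\beta_j$. If $\delta$ was chosen small enough, the following properties hold for all large $j$.
\begin{enumerate}[(a)]
\setlength{\itemsep}{3pt}
\item One period of $\gamma_j$ contains a pair of conjugate points in its interior. Hence $\ind(\gamma_j)\geq1$.
\item The tangent vectors of $\gamma_j$ lie in $\mathcal U$ outside an arc of bounded length. Hence $\gamma_j$ has at most $D$ defects, with $D$ independent of $j$.
\end{enumerate}
By Proposition~\ref{p:euler}, there is an even degree $q_j$ with $V_{q_j}(\gamma_j)\neq0$. By (a) and (V1), we have $q_j>0$. By (b) and Proposition~\ref{p:concentration}(i), we have $q_j\leq J$ with $J$ independent of $j$.

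Let $x_0:=\sigma(0)$. The points $\alpha_jx_0$ converge to $\psi\xi^+$. The points $\alpha_j^{-1}x_0$ stay at a bounded distance from $\beta_j^{-1}x_0$. The latter are the initial points of the minimizing segments $\beta_j^{-1}\sigma|_{[0,T_j]}$, which converge to $\sigma|_{(-\infty,0]}$. Hence $\alpha_j^{-1}x_0\to\xi^-$.

By \eqref{e:no_hairpin}, the Gromov products $(\alpha_jx_0\,|\,\alpha_j^{-1}x_0)_{x_0}$ are bounded. In a Gromov hyperbolic space, this implies that the translation length of $\alpha_j$ differs from $d(x_0,\alpha_jx_0)$ by a bounded amount. Therefore the length of the shortest closed geodesic homotopic to $\gamma_j$ tends to infinity.

By Corollary~\ref{c:odd}, for large $j$ no geodesic in $\Lambda_{\alpha_j}$ has local homology in the odd degrees $q_j-1$ and $q_j+1$. By (V3) and the long exact sequences of the sublevel sets, the local homology of $\gamma_j$ in degree $q_j$ cannot cancel, and so
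\[
H_{q_j}(\Lambda_{\alpha_j})\neq0.
\]
On the other hand, evaluation at $0$ is a fibration $\Lambda_{\alpha_j}\to\Mt$ whose fiber is a space of paths in $\Mt$ with fixed ends. Since $\Mt$ is contractible, $\Lambda_{\alpha_j}$ has no homology in positive degrees. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:A}(ii)]
By part (i), every geodesic of $\Mt$ is a line. In particular, no closed geodesic is contractible.

Let $\alpha\neq1$. The geodesics in $\Lambda_\alpha$ are lines translated by $\alpha$, so the length of their period is $\lim_k d(x_0,\alpha^kx_0)/k$. They are therefore all minimizers. They are also isolated, and by (V1) and (V3) each one contributes one dimension to $H_0(\Lambda_\alpha)$. Since $\Lambda_\alpha$ is connected, there is exactly one of them up to time translation.
\end{proof}

\end{document}
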